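\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\def\R{\mathbb{R}}
\def\M{\mathcal{M}}
\def\V{\mathcal{V}}
\def\E{\mathcal{E}}
\def\D{\mathcal{D}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\title{The volumes of conformal metrics of constant scalar curvature are well-ordered}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
On a closed smooth Riemannian manifold of any dimension $n\ge3$, not conformally diffeomorphic to the standard sphere, we prove that the conformal metrics with a given positive constant scalar curvature and a given volume form a compact set. The volumes which occur form a well-ordered set of order type at most $\omega^\omega$, and this order type is attained for every $n\ge30$. The deformation lemma and the Morse relations for the Yamabe functional remain valid in the dimensions where compactness fails.
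\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge3$, and put $c(n)=\frac{n-2}{4(n-1)}$ and $L_g=\Delta_g-c(n)R_g$. By the work of Yamabe, Trudinger, Aubin and Schoen (see \cite{LP}), some metric conformal to $g$ has constant scalar curvature. It is unique up to scaling unless $\lambda_1(-L_g)>0$. We assume this inequality throughout, and say that $g$ is of positive Yamabe type. The metric $u^{\frac4{n-2}}g$ has scalar curvature $4n(n-1)$ exactly when
\begin{equation}\label{yamabe}
-L_gu=n(n-2)u^{\frac{n+2}{n-2}},\qquad u>0 .
\end{equation}
Let $\M_g\subset C^\infty(M)$ be the set of solutions, and let
$$
\Vol(u):=\int_Mu^{\frac{2n}{n-2}}dV_g,\qquad \V_g:=\{\Vol(u)\mid u\in\M_g\}.
$$
On the standard sphere, $\M_g$ is noncompact and $\V_g$ consists of the single number $V_0:=2^{-n}|\mathbb S^n|$.

Schoen conjectured that $\M_g$ is compact in every other conformal class, with a view to a Morse theory for the Yamabe functional. He proved this in the locally conformally flat case \cite{Sch}. Low dimensions were settled by Li and Zhu \cite{LZhu}, Druet \cite{Dr}, Li and Zhang \cite{LZ} and Marques \cite{Ma05}. Khuri, Marques and Schoen \cite{KMS} reached $n\le24$, and derived the Morse inequalities in that range.

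The conjecture is false for $n\ge52$ by Brendle \cite{Br08}, and for $25\le n\le51$ by Brendle and Marques \cite{BM}. Marques \cite{Ma09} and Gong, Li and Matos \cite{GLM} determined the possible vanishing orders of the Weyl tensor at a blow-up point. Gong and Li \cite{GL} showed that for $n\ge25$ even $\V_g$ may be unbounded. These examples raise the question of what remains of the conjecture for an arbitrary smooth metric in high dimensions.

Our main theorem says that the conjecture becomes true, in all dimensions, when the volume is prescribed together with the scalar curvature.

\begin{thm}\label{main}
Let $n\ge3$, and let $(M,g)$ be smooth, of positive Yamabe type, and not conformally diffeomorphic to the standard sphere.
\begin{enumerate}[(i)]
\item For every $V$, the set $\{u\in\M_g\mid\Vol(u)=V\}$ is compact in $C^\infty(M)$ and has finitely many connected components. Every connected component of $\M_g$ is compact.
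\item The set $\V_g$ is well-ordered, that is, it contains no infinite strictly decreasing sequence. Each of its accumulation points has the form $V+kV_0$, with $V\in\V_g\cup\{0\}$ and an integer $k\ge1$.
\item For every $k\ge1$, the order type of $\V_g\cap(0,kV_0)$ is at most $\omega^k$. Hence that of $\V_g$ is at most $\omega^\omega$.
\end{enumerate}
\end{thm}

The bounds in (iii) cannot be improved.

\begin{thm}\label{sharp}
Let $M^n$ be a closed connected manifold which admits positive scalar curvature. If $n\ge30$, then $M$ has a smooth metric $\tilde g$ of positive Yamabe type such that $\V_{\tilde g}\cap(0,kV_0)$ has order type exactly $\omega^k$ for every $k\ge1$. In particular $\V_{\tilde g}$ has order type $\omega^\omega$. If $25\le n\le29$, there is such a metric for which $\V_{\tilde g}$ is unbounded and has order type at least $\omega^2$.
\end{thm}

\begin{rem}
The two theorems are an analogue of the J{\o}rgensen--Thurston theorem \cite{Gr}, by which the volumes of hyperbolic three-manifolds form a well-ordered set of type $\omega^\omega$ and each volume occurs finitely often. There, Dehn filling lowers the volume. Here, a solution near a bubbling configuration has less volume than the configuration.
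\end{rem}

The Morse theory survives as well. Let $S$ be the set of $u\in H^1(M)$ with $-\int uL_gu=1$ and $u_+\not\equiv0$. On $S$ let $E$ be the Yamabe functional, raised to the power $n/2$ and normalized as in Section \ref{s:morse}. Its critical points correspond to the elements of $\M_g$, and its critical values are $(n-2)\Vol(u)$.

\begin{thm}\label{morse}
Let $(M,g)$ be as in Theorem \ref{main}, with $n\ge6$.
\begin{enumerate}[(i)]
\item If $E$ has no critical value in $(c,c']$, then $\{E\le c\}$ is a strong deformation retract of $\{E\le c'\}$. If $c$ is not a critical value either, then the inclusion of $\{E<c\}$ in $\{E\le c'\}$ is a homotopy equivalence.
\item Suppose that all solutions are nondegenerate. Apart from one solution of Morse index zero, they can be arranged in disjoint pairs $(u,u')$ with $\operatorname{ind}u'=\operatorname{ind}u+1$ and $\Vol(u')>\Vol(u)$.
\end{enumerate}
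\end{thm}

By Theorem \ref{main}, for every $c$ some interval $(c,c']$ is free of critical values. So the topology of the sublevel sets changes only at true solutions. Part (ii) allows infinitely many solutions. If the numbers $C_j$ of solutions of index $j$ are finite for $j\le q$, it gives Schoen's inequality $\sum_{j\le q}(-1)^{q-j}C_j\ge(-1)^q$.

Theorems \ref{main} and \ref{morse} come from a one-sided {\L}ojasiewicz inequality for Palais--Smale sequences, which has a strictly negative term for each bubble (Proposition \ref{key}). The closest earlier work is Brendle's proof of the convergence of the Yamabe flow \cite{Br05,Br07}. He proved such an inequality along the flow, without the negative terms, and constructed test functions at every point with energy not above that of the sphere. The plan of Sections 4 and 5.1 is his, and the absence of decreasing sequences in $\V_g$ could be extracted from his arguments, although we have not found it stated. Compactness at fixed volume needs the strict inequality. We give a complete proof, in which the mass is handled variationally, as by Hermann and Humbert \cite{HH}. Related inequalities on bounded domains are due to Jin, Xiong and Zhou \cite{JXZ}. As in \cite{KMS,Br07}, the positive mass theorem is essential.

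For Theorem \ref{sharp} we take the local models of \cite{Br08,BM,Ma09} and, as in \cite{GL}, use several copies. The additional step is to attach a bubble to every solution already constructed, and to iterate. The threshold $n=30$ also occurs in the construction of singular solutions in \cite{HJWXZ}.

\medskip\noindent\textbf{An Open Problem.}
We do not determine the largest possible order type for $25\le n\le29$. Our results place it between $\omega^2$ and $\omega^\omega$.

\medskip\noindent\textbf{Organization of the paper.}
Section 2 fixes the setting and states the energy inequality. Section 3 treats the linearized operator and corrects the bubbles. Section 4 estimates the energy of one bubble. Section 5 proves the energy inequality and Theorems \ref{main} and \ref{morse}, and Section 6 proves Theorem \ref{sharp}. The appendix contains the expansion of the energy.

\medskip\noindent\textbf{Notations.}

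1. We write $p=\frac{n+2}{n-2}$, $\kappa=n(n-2)$ and $d=[\frac{n-2}2]$. Thus $2d\le n-2$ and $2d+4-n\ge1$. Unless stated otherwise $n\ge6$, so that $1<p\le2$.

2. Greek subscripts $\alpha,\beta$ refer to coordinates and are summed when repeated. The index $\nu$ of a sequence is often omitted, and $o(1)$ refers to $\nu\to\infty$.

3. $B_r\subset\R^n$ is the ball of radius $r$ about $0$, and $D$ is the Euclidean derivative. We fix a radial cutoff $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$, and put $\chi_r=\chi(\cdot/r)$.

4. On $H^1(M)$ we use $\langle u,v\rangle=-\int uL_gv$. On $\D^{1,2}(\R^n)$ we use $\int Du\cdot Dv$. These norms and their duals are all written $\|\cdot\|$.

\section{Preliminaries and Outline}

\subsection{Background Metric}

For each $\xi\in M$ there are a positive $\Lambda_\xi\in C^\infty(M)$ with $\Lambda_\xi(\xi)=1$, and coordinates $x\in B_{4r_0}$ centered at $\xi$, in which $g_\xi:=\Lambda_\xi^{\frac4{n-2}}g$ satisfies
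\begin{equation}\label{cnc}
g_\xi=e^h,\qquad \tr h=0,\qquad h=O(|x|^2),\qquad h(x)x=O(|x|^{2n}).
\end{equation}
To see this, take the conformal normal coordinates of \cite[Theorem 5.1]{LP} to order $2n$, and divide the metric by the $n$th root of its determinant. The data depend smoothly on $\xi$, up to a rotation of $x$, and $r_0$ is a small fixed number.

Let $H$ be the Taylor polynomial of $h$ of degree $d$. It lies in the space $\mathcal P$ of trace-free symmetric polynomial matrices with $H(x)x=0$ whose terms have degrees between $2$ and $d$.

We use the positive mass theorem in the following form. It is due to Schoen and Yau \cite{SY} for $n\le7$ and to Witten \cite{Wi} for spin manifolds. For all dimensions see Brendle and Wang \cite{BW}, and also \cite{SY22}. The reduction to special asymptotics and the equality case are explained in \cite{Lee}.

\begin{thm}\label{pmt}
Let $\hat g$ be a complete scalar-flat metric with one end, asymptotically flat of order greater than $\frac{n-2}2$. Unless $\hat g$ is the Euclidean metric,
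$$
\mathfrak m:=\lim_{R\to\infty}\int_{|y|=R}(D_\beta\hat g_{\alpha\beta}-D_\alpha\hat g_{\beta\beta})\frac{y_\alpha}{|y|}>0 .
$$
\end{thm}

\subsection{Approximate Solutions}

For $\zeta=(y,\mu)\in\R^n\times\R^+$, the bubble and its Jacobi fields are
$$
\sigma_\zeta(x)=\Big(\frac{\mu}{\mu^2+|x-y|^2}\Big)^{\frac{n-2}2},\qquad
Z_{\zeta,0}=\mu\partial_\mu\sigma_\zeta,\qquad Z_{\zeta,\alpha}=\mu\partial_{y_\alpha}\sigma_\zeta .
$$
We recall the following fact \cite{BE}.
\begin{itemize}
\item[(F)] The form $\int|Dw|^2-\kappa p\,\sigma_\zeta^{p-1}w^2$ on $\D^{1,2}$ has kernel spanned by the Jacobi fields, and it is nonnegative on $\{\int\sigma_\zeta^pw=0\}$.
\end{itemize}
For $\xi\in M$ and small $\mu$, define in the coordinates \eqref{cnc}
$$
b=b_{\xi,\mu}:=\Lambda_\xi\chi_{r_0}\sigma_{0,\mu},\qquad Z_\alpha:=\Lambda_\xi\chi_{r_0}Z_{(0,\mu),\alpha},
$$
$$
N_{\xi,\mu}:=\Big\{v\in H^1(M)\ \Big|\ \int_Mb^{p-1}Z_\alpha v=0,\ \alpha=0,\dots,n\Big\}.
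$$
We also use the weights $\rho:=\mu+\dist(\xi,\cdot)$ and $\Theta:=\mu^{\frac{n-2}2}\rho^{2-n}$. Then $b+|Z_\alpha|\le C\Theta$, and \eqref{cnc} gives $|L_gb+\kappa b^p|\le C\Theta$.

Sequences $(\xi_i,\mu_i)$, $1\le i\le k$, are called \emph{separated} if $\mu_i\to0$ and
$$
\frac{\mu_i}{\mu_j}+\frac{\mu_j}{\mu_i}+\frac{\dist(\xi_i,\xi_j)^2}{\mu_i\mu_j}\to\infty\qquad\text{for }i\ne j .
$$

\subsection{Functionals and Operators}

The nonzero critical points of
$$
I(u)=I_g(u):=\int\tfrac12|\nabla u|^2+\tfrac{c(n)}2R_gu^2-\tfrac{(n-2)^2}2u_+^{p+1}
$$
are the elements of $\M_g$, and there $I=(n-2)\Vol$. We use the same notation for metrics on $\R^n$, and put $I_0:=(n-2)V_0$, the energy of a bubble. The functional is of class $C^2$, and
\begin{equation}\label{holder}
\|I''(u)-I''(v)\|\le C\|u-v\|^{p-1}.
\end{equation}

Let $u_\nu$ be a Palais--Smale sequence at level $c$, so that $I(u_\nu)\to c$ and $I'(u_\nu)\to0$. Testing with the negative part shows that this part tends to zero. By Struwe's theorem \cite{St}, \cite[Chapter 3]{DHR}, along a subsequence
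\begin{equation}\label{struwe}
\Big\|u_\nu-u_\infty-\sum_{i=1}^kb_{\xi_i,\mu_i}\Big\|\to0,\qquad c=I(u_\infty)+kI_0,
\end{equation}
where $k\ge0$, $u_\infty\in\M_g\cup\{0\}$ and the $(\xi_i,\mu_i)$ are separated.

Near a solution $u_\infty\in\M_g$ we use the standard analytic reduction, valid for all $n\ge3$; see \cite{Br05,CCR}. Let $\psi_1,\dots,\psi_q$ be an $L^2$-orthonormal basis of $\ker I''(u_\infty)$, and let $\ell(v)=(\int\psi_lv)_{l\le q}$. The analytic implicit function theorem in $C^{2,1/2}(M)$ gives, for small $z\in\R^q$, positive functions $u_z$ with $u_0=u_\infty$ and
\begin{equation}\label{uz}
\ell(u_z-u_\infty)=z,\qquad -L_gu_z-\kappa u_z^p=\sum_l\partial_l\Phi(z)\psi_l,\qquad\Phi(z):=I(u_z).
\end{equation}
The function $\Phi$ is real analytic. By {\L}ojasiewicz's inequality there is $\gamma\in(0,1]$ with
\begin{equation}\label{loj}
|\Phi(z)-\Phi(0)|\le C|\nabla\Phi(z)|^{1+\gamma}.
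\end{equation}
The solutions near $u_\infty$ are the $u_z$ with $\nabla\Phi(z)=0$. Hence $\M_g$ is locally connected, as analytic sets are, and $\Vol$ is locally constant on $\M_g$.

\subsection{Outline}

In Sections 4 and 5, $(M,g)$ is not conformally diffeomorphic to the standard sphere. Our aim is the following inequality.

\begin{prop}\label{key}
Let $u_\nu$ be a Palais--Smale sequence at level $c$ satisfying \eqref{struwe}. There are $\gamma,C>0$ such that, for large $\nu$,
$$
I(u_\nu)\le c+C\|I'(u_\nu)\|^{1+\gamma}-C^{-1}\sum_{i=1}^k\mu_i^{n-2}.
$$
\end{prop}

We replace each $b_{\xi,\mu}$ by an exact solution $U_{\xi,\mu}$ of a projected equation, and show that $I(U_{\xi,\mu})<I_0$. The interactions of the bubbles with one another and with $u_\infty$ lower the energy further. The only term which can raise it is $\Phi(z)-\Phi(0)$, and \eqref{loj} makes this term smaller than the interactions.

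\section{Linearized Elliptic Operator}

\subsection{Invertibility}

\begin{prop}\label{inv}
Let $\ell:H^1(M)\to\R^q$ be linear, bounded and onto. Let $u_\nu\to u$ in $H^1(M)$, where $I''(u)$ is invertible on $\ker\ell$. Let $(\xi_i,\mu_i)$ be separated. Then for large $\nu$ the form $I''(u_\nu+\sum b_{\xi_i,\mu_i})$ is invertible on $N:=\ker\ell\cap\bigcap_iN_{\xi_i,\mu_i}$, with uniformly bounded inverse.
\end{prop}

\begin{proof}
The form is symmetric. So it suffices to exclude $w_\nu\in N$ with $\|w_\nu\|=1$ whose images tend to zero in $N^*$.

The functionals defining the $N_{\xi_i,\mu_i}$ have norms between two positive constants. They are asymptotically orthogonal to each other and to the components of $\ell$. Hence $N$ contains, up to an error $o(1)$, any fixed element of $\ker\ell$. The same holds for any fixed $\varphi\in\D^{1,2}$ with $\int\sigma_{0,1}^{p-1}Z_{(0,1),\alpha}\varphi=0$ for all $\alpha$, after it is rescaled to the $i$th bubble and cut off.

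Testing with the first kind of function shows that $w_\nu\rightharpoonup0$. Testing with the second kind and using (F) shows that the rescalings of $w_\nu$ at each bubble tend weakly to zero. Therefore $\int(u_\nu+\sum b_{\xi_i,\mu_i})_+^{p-1}w_\nu^2\to0$. Testing with $w_\nu$ now gives $\|w_\nu\|\to0$, a contradiction.
\end{proof}

\subsection{Projected Bubbles}

\begin{prop}\label{proj}
For small $\mu$ there is $U=U_{\xi,\mu}\in b+N_{\xi,\mu}$, continuous in $(\xi,\mu)$, such that
\begin{equation}\label{Ueq}
-L_gU=\kappa U^p+\sum_\alpha t_\alpha b^{p-1}Z_\alpha,
\end{equation}
$$
\|U-b\|+\sum_\alpha|t_\alpha|\le C\mu,\qquad C^{-1}\Theta\le U\le C\Theta .
$$
\end{prop}

\begin{proof}
The kernel of $\mathcal G=(-L_g)^{-1}$ is comparable to $\dist^{2-n}$. Hence
$$
\mathcal G(\rho^{-1}\Theta)\le C\rho\Theta,\qquad \mathcal G(\Theta^p)\le C\Theta,\qquad \mathcal G(\Theta^p1_{\{\rho\le2\mu\}})\ge C^{-1}\Theta .
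$$
Put $|\phi|_*=\sup|\phi|/(\rho\Theta)$ and $|f|_{**}=\sup\rho|f|/\Theta$. If $|f|_{**}\le1$, then $\|f\|_{L^{2n/(n+2)}}\le C\mu$. Proposition \ref{inv}, with $u=0$ and $q=0$, gives a unique solution $\phi\in N_{\xi,\mu}$ of
$$
-L_g\phi-\kappa pb^{p-1}\phi=f+\sum t_\alpha b^{p-1}Z_\alpha,
$$
and $\|\phi\|+\sum|t_\alpha|\le C\mu$. Interior estimates at scale $\mu$ give $|\phi|\le C_R\rho\Theta$ on $\{\rho\le R\mu\}$. Since $\Theta^{p-1}=\mu^2\rho^{-4}$, we get $|b^{p-1}\phi|_{**}\le C_R+CR^{-2}|\phi|_*$. Applying $\mathcal G$ and fixing $R$ large, we find $|\phi|_*\le C$.

Next, $|L_gb+\kappa b^p|_{**}\le C$ and $(\rho\Theta)^{p-1}\le\mu^{p-1}\rho^{-2}$. So the remainder $(b+\phi)_+^p-b^p-pb^{p-1}\phi$ has Lipschitz constant $O(\mu^{p-1})$, from $|\cdot|_*$ to $|\cdot|_{**}$, on bounded sets. The contraction principle gives $U=b+\phi$ with $|\phi|_*\le C$, depending continuously on the parameters and solving \eqref{Ueq} with $U_+$ on the right. Finally, $U\ge C^{-1}\Theta$ on $\{\rho\le2\mu\}$. Applying $\mathcal G$ to the equation gives $U\ge(C^{-1}-C\mu)\Theta$ on $M$.
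\end{proof}

\section{The Energy of One Bubble}

\begin{prop}\label{one}
For all $\xi\in M$ and all sufficiently small $\mu$, uniformly in $\xi$,
$$
I(U_{\xi,\mu})\le I_0-C^{-1}\mu^{n-2}.
$$
\end{prop}

We first prove three lemmas. On $\R^n$ we write $\sigma=\sigma_{0,\mu}$, $\rho=\mu+|x|$ and $r=|x|$. For a trace-free symmetric tensor $h$, put
$$
\E(h):=\int\sigma^2\big(|Dh|^2+\rho^{-2}|h|^2\big),\qquad
Q(h,w):=\frac12\frac{d^2}{dt^2}\Big|_{t=0}I_{e^{th}}(\sigma+tw).
$$
The properties of $Q$ are collected in Lemma \ref{expansion}. For a vector field $Y$, let $\D Y:=D_\alpha Y_\beta+D_\beta Y_\alpha-\frac2n(\dv Y)\delta_{\alpha\beta}$.

\subsection{The Second Variation}

\begin{lem}\label{second}
Let $h$ be smooth, trace-free and compactly supported. There are $w\in\D^{1,2}$ and a smooth vector field $Y$ such that
$$
\|w\|^2\le C\E(h),\qquad \int\sigma^pw=0,\qquad Q(h,w)\le-C^{-1}\int\sigma^2\rho^{-2}|h-\D Y|^2 .
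$$
\end{lem}

\begin{proof}
By scaling let $\mu=1$. The metric $\bar g=\sigma^{\frac4{n-2}}\delta$ is the round metric of curvature $4$ on $\mathbb S^n$. The tensor $\bar h=\sigma^{\frac4{n-2}}h$ is smooth on $\mathbb S^n$, and $\|\bar h\|_{H^1(\bar g)}^2\le C\E(h)$. York's decomposition reads
$$
\bar h=T+\mathcal L_Y\bar g-\tfrac2n(\dv_{\bar g}Y)\bar g,\qquad\|Y\|_{H^2(\bar g)}\le C\|\bar h\|_{H^1(\bar g)},
$$
with $T$ trace-free and divergence-free. Put $w=\frac{n-2}{2n}\sigma\dv_{\bar g}Y$. The first two assertions follow.

The path $g_t=(\sigma+tw)^{\frac4{n-2}}e^{th}$ has initial velocity $T+\mathcal L_Y\bar g$, and
$$
I_{e^{th}}(\sigma+tw)=\int_{\mathbb S^n}\Big(\frac{c(n)}2R_{g_t}-\frac{(n-2)^2}2\Big)dV_{g_t}.
$$
The functional on the right is invariant under diffeomorphisms, and $\bar g$ is a critical point of it. So $\mathcal L_Y\bar g$ is in the kernel of its Hessian. The second variation formula \cite[4.60]{Be} gives
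$$
Q(h,w)=-\frac{c(n)}8\int_{\mathbb S^n}|\nabla T|^2+8|T|^2 .
$$
We have $|T|_{\bar g}=|h-\D Y|$. By Kato's inequality and conformal covariance, the last integral is at least $C^{-1}\int_{\R^n}|D(\sigma|T|_{\bar g})|^2$. Hardy's inequality finishes the proof.
\end{proof}

\begin{lem}\label{poly}
Let $\Omega=B_s$ or $\Omega=B_{2s}\setminus B_s$. For all $H\in\mathcal P$ and all smooth $Y$,
$$
\|H\|_{L^2(\Omega)}\le C(n)\|H-\D Y\|_{L^2(\Omega)} .
$$
\end{lem}

\begin{proof}
By scaling let $s=1$. The linearized Weyl tensor $W'$ is a second order operator with constant coefficients, and $W'\D=0$. So $\|W'H\|_{H^{-2}(\Omega)}\le C\|H-\D Y\|_{L^2(\Omega)}$. It suffices to show that $W'$ is injective on the finite-dimensional space $\mathcal P$.

Let $H\in\mathcal P$ be homogeneous of degree $m\ge2$, with $W'H=0$. By the linearized Weyl--Schouten theorem, $H_{\alpha\beta}=D_\alpha X_\beta+D_\beta X_\alpha-2f\delta_{\alpha\beta}$ with homogeneous polynomials $X$ and $f$. The condition $Hx=0$ reads $mX+D(x\cdot X)=2fx$, and it implies $x\cdot X=r^2f/(m+1)$. Take the divergence and use $\dv X=nf$. This gives
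$$
r^2\Delta f=-(n-2)m(m-1)f .
$$
The eigenvalues of $r^2\Delta$ on homogeneous polynomials are nonnegative. Hence $f=0$, and then $X=0$.
\end{proof}

\subsection{The Mass}

Fix $\xi$ and use the metric $g_\xi$. For $\psi\in C_c^\infty(M\setminus\{\xi\})$ and small $\delta$, put $\Gamma_\psi=\chi_{r_0}r^{2-n}+\psi$ and
$$
J_\delta(\psi):=\int_{M\setminus B_\delta}\big(|\nabla\Gamma_\psi|^2+c(n)R\,\Gamma_\psi^2\big)-\int_{\R^n\setminus B_\delta}\big(|\nabla r^{2-n}|^2+c(n)R\,r^{4-2n}\big).
$$
The second integral is taken in the metric $e^{\chi_\delta h}$.

\begin{lem}\label{mass}
If $H=0$ at $\xi$, then $\lim_{\delta\to0}J_\delta(\psi)$ exists, and it is negative for some $\psi$.
\end{lem}

\begin{proof}
Up to an error $O(r^{2n-1})$, $h$ is trace-free with $hx=0$, and so is $\chi_\delta h$. For such a tensor, the divergence theorem shows that $D_{\alpha\beta}h_{\alpha\beta}$ has integral zero over every ball centered at $0$. Since $h=O(r^{d+1})$, both $e^h$ and $e^{\chi_\delta h}$ satisfy
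$$
R=O(r^{d-1}),\qquad r^{1-n}\int_{\partial B_r}R=O(r^{2d}),\qquad Lr^{2-n}=-c(n)Rr^{2-n}+O(r^{n-1}).
$$
Integrate by parts in both terms of $J_\delta$. The boundary terms cancel, and what remains of the second term is $O(\delta^{2d+4-n})$. So the limit exists and equals
$$
J(\psi)=-\lim_{\delta\to0}\int_{M\setminus B_\delta}\Gamma_\psi L\Gamma_\psi=J(0)-2\int\psi L\Gamma_0+\|\psi\|^2 .
$$
Here $L\Gamma_0=O(r^{d+1-n})$ lies in $L^{\frac{2n}{n+2}}$. Put $\psi_0=(-L)^{-1}L\Gamma_0$. Then $D^j\psi_0=O(r^{d+3-n-j})$, and $G=\Gamma_0+\psi_0$ is the Green's function with pole $\xi$. As $C_c^\infty(M\setminus\{\xi\})$ is dense in $H^1(M)$, Green's formula gives
$$
\inf J=-\lim_{\delta\to0}\int_{M\setminus B_\delta}GL\Gamma_0=-\lim_{\delta\to0}\int_{\partial B_\delta}\big(r^{2-n}\partial_r\psi_0-\psi_0\partial_rr^{2-n}\big).
$$

In the coordinates $y=x/r^2$, the scalar-flat metric $\hat g=G^{\frac4{n-2}}g_\xi$ equals $f^{\frac4{n-2}}e^{\hat h}$. Here $f=1+r^{n-2}\psi_0$ and $\hat h=h+O(r^{2n-1})$. Thus $\hat g$ is asymptotically flat of order $d+1>\frac{n-2}2$. The tensor $\hat h$ contributes nothing to $\mathfrak m$, because $\tr\hat h=0$ and $\hat hy$ is negligible. So
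$$
c(n)\mathfrak m=-\lim_{R\to\infty}\int_{|y|=R}\partial_{|y|}f=-\inf J .
$$
Since $(M,g)$ is not conformal to the sphere, $\hat g$ is not Euclidean. Theorem \ref{pmt} gives $\inf J<0$.
\end{proof}

\subsection{Proof of Proposition \ref{one}}

Take any sequence with $\xi_\nu\to\xi$ and $\mu=\mu_\nu\to0$, and choose the coordinates \eqref{cnc} at $\xi_\nu$ so that they converge. By conformal covariance we work with $g_{\xi_\nu}$ and drop $\Lambda_{\xi_\nu}$. Put
$$
A^2:=\int_{B_{r_0}}\sigma^2\rho^{-2}|H|^2,\qquad a^2:=A^2+\mu^{n-2},
$$
so that $a\to0$. Along a subsequence, $\mu^{n-2}/a^2\to\tau\in[0,1]$. It suffices to prove
\begin{equation}\label{goal}
\limsup_{\nu\to\infty}a^{-2}\big(I(U)-I_0\big)<0 .
\end{equation}

(a) \emph{Sizes.} Let $|H|_{\mathcal P}$ be a norm on $\mathcal P$. We use the equivalence of norms on $\mathcal P$, after rescaling, on $B_\mu$ and on each dyadic annulus. As $2d\le n-2$, each annulus between $\mu$ and $r_0$ contributes at least $C^{-1}\mu^{n-2}|H|_{\mathcal P}^2$ to $A^2$. Hence
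\begin{equation}\label{Hsmall}
\mu^{n-2}|H|^2_{\mathcal P}=o(a^2).
\end{equation}
In particular, if $\tau>0$, then $H=0$ at the limit point $\xi$. For fixed $s\le2r_0$ and large $\nu$ we also get, with $C$ independent of $s$,
\begin{equation}\label{sizes}
\E(\chi_sH)\le Ca^2,\qquad \E(\chi_s(h-H))\le Cs^{2d+4-n}\mu^{n-2}\le Cs\,a^2 .
\end{equation}

(b) \emph{A comparison principle.} We claim that
\begin{equation}\label{compare}
\|v-b\|=O(a),\quad\int b^p(v-b)=o(a)\quad\Longrightarrow\quad I(U)\le I(v)+o(a^2).
\end{equation}
Apply Lemma \ref{expansion} to $\chi_{2r_0}h$. Outside $B_{r_0}$, the functions $\sigma$, $b$ and $Z_\alpha$ are $O(\mu^{\frac{n-2}2})$ in $C^2$. So \eqref{sizes} gives
$$
\|I'(b)\|\le Ca,\qquad |I'(b)b|+\sum_\alpha|I'(b)Z_\alpha|\le Ca^2 .
$$
By Proposition \ref{inv} and \eqref{holder}, $\phi=U-b$ satisfies $\|\phi\|\le Ca$, and
$$
I'(U)=I'(b)+I''(b)\phi+o(a).
$$
Test this with $Z_\alpha$. Since $\|I''(b)Z_\alpha\|\to0$, we get $t_\alpha=o(a)$, and so $\|I'(U)\|=o(a)$. Now test with $b$. Since $I''(b)(\phi,b)=I'(b)\phi-\kappa(p-1)\int b^p\phi$, we get $\int b^p\phi=o(a)$.

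For $v$ as in \eqref{compare}, $\varphi=(v-U)/a$ is therefore bounded, and $\int b^p\varphi\to0$. Applying (F) to the weak limit of its rescaling gives $\liminf I''(U)(\varphi,\varphi)\ge0$. Taylor's formula at $U$ proves \eqref{compare}.

(c) \emph{The test function.} If $\tau>0$, choose $\psi$ by Lemma \ref{mass}. Otherwise let $\psi=0$. Fix a small $\delta$, so that $\psi$ vanishes on $B_{2\delta}$, and put
$$
h_1=\chi_{\delta^2}H,\qquad h_2=\chi_\delta h .
$$
Let $w$ and $Y$ be given by Lemma \ref{second} for $h_1$. Choose a cutoff $0\le\eta\le1$, equal to $1$ on $B_{2\delta^2}$ and supported in $B_\delta$, with $|D\eta|\le C/(r|\log\delta|)$. Define
$$
v=b+\eta w+\mu^{\frac{n-2}2}\psi .
$$
It satisfies the hypotheses of \eqref{compare}, because $\int\sigma^pw=0$.

On $B_\delta$ the metric is $e^{h_2}$ and $v=\sigma+\eta w$. Outside $B_\delta$, $\mu^{-\frac{n-2}2}v\to\Gamma_\psi$ and $\mu^{-\frac{n-2}2}\sigma\to r^{2-n}$. Consequently
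$$
I(v)=I_{e^{h_2}}(\sigma+\eta w)+\tfrac12\mu^{n-2}\big(J_\delta(\psi)+o(1)\big).
$$
Below, $C$ does not depend on $\delta$. By \eqref{Hsmall} and \eqref{sizes}, $\E(h_2-h_1)\le(C\delta+o(1))a^2$. So Lemma \ref{expansion} gives
$$
I_{e^{h_2}}(\sigma+\eta w)\le I_0+Q(h_1,\eta w)+(C\delta^{1/2}+o(1))a^2 .
$$
Since $\eta=1$ on the support of $h_1$, Hardy's inequality yields
\begin{align*}
Q(h_1,\eta w)-Q(h_1,w)&=\frac12\int|D(\eta w)|^2-|Dw|^2+\kappa p(1-\eta^2)\sigma^{p-1}w^2\\
&\le\big(C|\log\delta|^{-1}+o(1)\big)a^2 .
\end{align*}
Finally, apply Lemma \ref{poly} on $B_\mu$ and on the dyadic annuli inside $B_{\delta^2}$. With Lemma \ref{second} and \eqref{Hsmall}, this gives
$$
Q(h_1,w)\le-C^{-1}\int_{B_{\delta^2/2}}\sigma^2\rho^{-2}|H|^2=-C^{-1}A^2+o(a^2).
$$
Together with \eqref{compare}, these estimates show that
$$
\limsup_{\nu\to\infty}a^{-2}(I(U)-I_0)\le-C^{-1}(1-\tau)+\frac\tau2J_\delta(\psi)+\frac C{|\log\delta|}.
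$$
The right side is negative for small $\delta$. This proves \eqref{goal}. \qed

\section{Nonlinear Estimates and the Solution Space}

\subsection{Proof of Proposition \ref{key}}

We write $u=u_\nu$. If $u_\infty\ne0$, we use $\ell$ and $u_z$ from \eqref{uz}, and put $U_0=u_z$ and $\Theta_0=1$. If $u_\infty=0$, we omit $\ell$, $z$ and the index $0$. For $i\ge1$ let $U_i=U_{\xi_i,\mu_i}$, with weight $\Theta_i$. Put $\Sigma=\sum U_i$ and $w=u-\Sigma$.

(a) \emph{Choice of parameters.} Let $z$ vary near $0$. Move each $\xi_i$ by $\mu_iy_i$ and multiply $\mu_i$ by $\lambda_i$, with $\zeta_i=(y_i,\lambda_i)$ near $(0,1)$. The condition
$$
w\in N:=\ker\ell\cap\bigcap_iN_{\xi_i,\mu_i}
$$
is the vanishing of a continuous map of $(z,\zeta_1,\dots,\zeta_k)$. By \eqref{struwe}, this map converges uniformly to the map with components
$$
-z\qquad\text{and}\qquad\int\sigma_{\zeta_i}^{p-1}Z_{\zeta_i,\alpha}(\sigma_{0,1}-\sigma_{\zeta_i}).
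$$
The limit has a nondegenerate zero at $z=0$, $\zeta_i=(0,1)$. By Brouwer's degree we can choose the parameters so that $w\in N$, $z\to0$ and $\zeta_i\to(0,1)$. Then $\|w\|\to0$, and each $\mu_i$ has changed by a factor $1+o(1)$.

(b) \emph{Interactions.} Put $\epsilon:=\sum_{i\ne j}\int\Theta_i^p\Theta_j$. By the standard estimates for products of bubbles \cite[Part 1]{Ba}, the integrals $\int\Theta_i^p\Theta_j$ and $\int\Theta_j^p\Theta_i$ are comparable, $\epsilon\to0$, and
\begin{equation}\label{overlap}
\int(\Theta_i\Theta_j)^{\frac{p+1}2}=o(\epsilon)\qquad(i\ne j).
\end{equation}
For the index $0$ these follow by direct integration: the first two integrals are of order $\mu_j^{(n-2)/2}$, and the one in \eqref{overlap} is $O(\mu_j^{n/2}|\log\mu_j|)$.

Each $U_i$ is comparable to $\Theta_i$. Expanding about the largest summand and using $p\le2$, we obtain
\begin{gather*}
0\le f:=\Sigma^p-\sum U_i^p\le C\sum_{i\ne j}(\Theta_i\Theta_j)^{\frac p2},\\
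\Big|\Sigma^{p+1}-\sum U_i^{p+1}-(p+1)\sum_{i\ne j}U_i^pU_j\Big|\le C\sum_{i\ne j}(\Theta_i\Theta_j)^{\frac{p+1}2}.
\end{gather*}
The first line and \eqref{overlap} give $\|f\|_{L^{2n/(n+2)}}^2=o(\epsilon)$. For $i<j$, equation \eqref{Ueq} gives $\langle U_i,U_j\rangle=\kappa\int U_j^pU_i+o(\epsilon)$. So the second line gives
\begin{equation}\label{sum}
I(\Sigma)=\sum I(U_i)-\kappa\sum_{i<j}\int U_i^pU_j+o(\epsilon)\le\sum I(U_i)-C^{-1}\epsilon .
\end{equation}

(c) \emph{The remainder.} Each $I'(U_i)$ vanishes on $N$. Hence $I'(\Sigma)=-\kappa f$ on $N$. By Proposition \ref{inv} and \eqref{holder},
\begin{equation}\label{rem}
\|w\|^2\le C\|I'(u)\|^2+o(\epsilon),\qquad I(u)\le I(\Sigma)+C\|I'(u)\|^2+o(\epsilon).
\end{equation}

(d) \emph{The weak limit.} Suppose that $u_\infty\ne0$. Put $v=u-u_z=\sum_{i\ge1}U_i+w$ and $Y_l=\partial_{z_l}u_z$, which is uniformly bounded. Then
$$
I'(u)Y_l=\partial_l\Phi(z)+I''(u_z)(Y_l,v)-\kappa\int\big(u_+^p-u_z^p-pu_z^{p-1}v\big)Y_l .
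$$
Differentiating \eqref{uz} and using $\ell(w)=0$, we get
$$
|I''(u_z)(Y_l,v)|\le C|\ell(v)|\le C\sum_{i\ge1}\int\Theta_i\le C\epsilon .
$$
Since $u_z$ lies between two positive constants,
$$
|u_+^p-u_z^p-pu_z^{p-1}v|\le C\min\{|v|^p,v^2\}\le C\sum_{i\ge1}\Theta_i^p+Cw^2 .
$$
Thus $|\nabla\Phi(z)|\le C(\|I'(u)\|+\epsilon)$. By \eqref{loj},
$$
I(U_0)\le I(u_\infty)+C\|I'(u)\|^{1+\gamma}+o(\epsilon).
$$

Combining this with \eqref{sum}, \eqref{rem} and Proposition \ref{one} proves Proposition \ref{key}. If $u_\infty=0$, step (d) is not needed and $\gamma=1$. \qed

\subsection{Proof of the Main Theorem}

Let $u_\nu\in\M_g$ with $\Vol(u_\nu)\to V$. We claim that, along a subsequence, one of the following holds:
\begin{enumerate}[(A)]
\item $u_\nu$ converges in $C^\infty(M)$ to a solution, and $\Vol(u_\nu)=V$;
\item $\Vol(u_\nu)<V$, and $V-kV_0\in\V_g\cup\{0\}$ for some $k\ge1$.
\end{enumerate}
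Let $n\ge6$ and use \eqref{struwe}. If $k\ge1$, Proposition \ref{key} gives (B). If $k=0$, the convergence is strong in $H^1$, and hence smooth by the Brezis--Kato argument \cite{BK}. The limit is nonzero by the Sobolev inequality, and $\Vol$ is locally constant on $\M_g$. So (A) holds. For $n\le5$, (A) follows in the same way from the compactness of $\M_g$ \cite{LZhu,Dr}.

If $\Vol(u_\nu)=V$ for all $\nu$, then (B) is impossible. So each level set of $\Vol$ is compact. It is locally connected, and therefore has finitely many components. Every component of $\M_g$ is a closed subset of one level set. This proves (i).

A strictly decreasing sequence of volumes satisfies neither (A) nor (B). A convergent sequence of distinct volumes must satisfy (B). This proves (ii).

For (iii), let $T=\{V+jV_0\mid V\in\V_g\cup\{0\},\ j=0,1,2,\dots\}$. It is a locally finite union of well-ordered sets, so it is well-ordered. By (ii), its derived set satisfies $T'\subset T+V_0$. Hence $T$ is closed, and its $k$th derived set lies in $[kV_0,\infty)$. A closed well-ordered subset of $\R$ is homeomorphic to its ordinal. So the element of $T$ in position $\omega^k$, if it exists, lies in the $k$th derived set and is at least $kV_0$. This proves (iii). \qed

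\subsection{Morse Theory}\label{s:morse}

We prove Theorem \ref{morse}. For $u\in S$ put
$$
E(u):=\max_{t>0}I(tu)=I(t(u)u)=\tfrac1nt(u)^2 .
$$
Then $E\in C^2(S)$ and $\nabla E(u)=t(u)\nabla I(t(u)u)$. On each sublevel set $E^c:=\{E\le c\}$, the function $t(u)$ lies between two positive constants. These sets are complete and $\nabla E$ is bounded on them, so the negative gradient flow exists for all positive times. The space $S$ is contractible: deform $u$ to $u_+$, and then $u_+$ to a constant.

For every $c$ there are $\delta,\gamma,C>0$ such that
\begin{equation}\label{above}
E(u)-c\le C\|\nabla E(u)\|^{1+\gamma}\qquad\text{whenever }c<E(u)<c+\delta .
\end{equation}
Otherwise there are $u_\nu$ with $\nu\|\nabla E(u_\nu)\|^{1+1/\nu}<E(u_\nu)-c<1/\nu$. Then $t(u_\nu)u_\nu$ is a Palais--Smale sequence which violates Proposition \ref{key}.

Put $\theta=\gamma/(1+\gamma)$. Along the flow, \eqref{above} gives $\frac d{dt}(E-c)^\theta\le-C^{-1}\|\nabla E\|$. So for $s<\delta$, the part of a flow line in $\{c<E\le c+s\}$ has length at most $Cs^\theta$. In particular every flow line converges to a critical point, as we see by taking for $c$ the limit of $E$ along it.

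(i) Let $c<E(u)\le c'$. The flow line of $u$ cannot converge at a level above $c$, so it crosses every level in $(c,E(u)]$. For $s\in(0,1]$ let $\eta_s(u)$ be its point at the level $c+s(E(u)-c)$, and let $\eta_s$ be the identity on $E^c$. By the length estimate, $\eta$ is continuous and converges uniformly as $s\to0$. This gives the retraction.

Write $E^{<c}=\{E<c\}$, and let $K_c$ be the critical set at level $c$. The time-one map of the flow sends $E^c$ into $E^{<c}\cup K_c$. So the inclusion
\begin{equation}\label{pairs}
(E^{<c}\cup K_c,E^{<c})\subset(E^c,E^{<c})
\end{equation}
is a homotopy equivalence of pairs. The case $K_c=\emptyset$ completes (i).

(ii) We use homology with rational coefficients. Each $K_c$ is finite by Theorem \ref{main}. By \eqref{pairs}, excision and the Morse lemma, $\dim H_q(E^c,E^{<c})$ is the number of points of index $q$ in $K_c$. By (i) and the compactness of chains, for every $c\le\infty$ the space $H_*(E^{<c})$ is the direct limit of the $H_*(E^{c'})$ over the critical values $c'<c$.

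We construct bases of these spaces by transfinite induction on the critical values. Each basis element is attached to a critical point whose index is its degree, and the elements are well-ordered by the time of their creation.

Suppose that a basis of $H_*(E^{<c})$ is given, and let $\iota_q:H_q(E^{<c})\to H_q(E^c)$ be the natural map. By exactness, $K_c$ has $\dim\operatorname{coker}\iota_q+\dim\ker\iota_{q-1}$ points of index $q$. Attach $\dim\operatorname{coker}\iota_q$ of them to new classes which span a complement of the image of $\iota_q$. Put $\ker\iota_{q-1}$ in echelon form, with the latest basis elements as pivots. Discard the pivots, and pair their critical points with the remaining points of index $q$ in $K_c$. We obtain a basis of $H_*(E^c)$, and each discarded class has become a combination of earlier classes.

In a direct limit, the classes which were never discarded are independent. They also span. Otherwise there would be an earliest class outside their span; it was discarded, so it is a combination of earlier classes, which is absurd. At the end we have a basis of $H_*(S)$, and it consists of one class of degree zero. All other critical points have been paired. \qed

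\section{Metrics with Order Type $\omega^\omega$}

\subsection{The Local Model}

Let $m=8$ for $25\le n\le29$, let $m=6$ for $30\le n\le51$, and let $m=4$ for $n\ge52$. The next statement is proved in \cite{BM}, \cite{Ma09} and \cite{Br08}, in this order. Our $F$ is half of the function used there.

\begin{prop}\label{model}
There is a trace-free, divergence-free, symmetric polynomial matrix $\hat H$ of degree $m$ on $\R^n$ such that
$$
F(\zeta):=\int_{\R^n}\frac14(\hat H^2)_{\alpha\beta}D_\alpha\sigma_\zeta D_\beta\sigma_\zeta-\frac{c(n)}8|D\hat H|^2\sigma_\zeta^2+\frac12\hat H_{\alpha\beta}D_{\alpha\beta}\sigma_\zeta\,w_\zeta
$$
has a strict local minimum at a point $\zeta_0$, with $F(\zeta_0)<0$. Here $w_\zeta\in\D^{1,2}$ solves $\Delta w+\kappa p\sigma_\zeta^{p-1}w=\hat H_{\alpha\beta}D_{\alpha\beta}\sigma_\zeta$.
\end{prop}

Let $Q_\zeta$ be the form $Q$ for the bubble $\sigma_\zeta$. By Lemma \ref{expansion}, $F(\zeta)$ is the critical value of $Q_\zeta(\hat H,\cdot)$ on any closed complement of the Jacobi fields.

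\subsection{Attaching Bubbles}

The solutions we construct may be degenerate, so we keep track of a more stable object. A \emph{well} for $g$ consists of the following data:
\begin{itemize}
\item a linear surjection $\ell:H^1(M)\to\R^q$, given by integration against bounded functions;
\item a bounded open set $O\subset\R^q$ and a continuous family $u_z$, $z\in\overline O$, such that $\ell(u_z)=z$, $I'(u_z)=0$ on $\ker\ell$, and $I''(u_z)$ is invertible on $\ker\ell$.
\end{itemize}
We require that $\min_{\overline O}I(u_z)<\min_{\partial O}I(u_z)$, and call the left side the \emph{level} of the well. The \emph{trivial well} has $q=0$, $u=0$ and level $0$.

By the implicit function theorem, $z\mapsto u_z$ is $C^1$ on $O$. So the level is a critical value of $I$. For the same reason a well continues to all metrics $C^2$-close to $g$, and its level is continuous in the metric.

\begin{prop}\label{glue}
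Let $g$ be of positive Yamabe type and Euclidean on a coordinate ball $B\subset M$. Let $k\ge1$ and $\varepsilon>0$, and let finitely many wells be given. Assume that $n\ge30$, or that $n\ge25$ and only the trivial well is given. Then there are metrics $g'$, arbitrarily $C^\infty$-close to $g$ and equal to $g$ outside $B$, with the following property. For each given well, whose continuation to $g'$ has level $c'$, the metric $g'$ has another well whose level $c''$ satisfies
$$
0<c'+kI_0-c''<\varepsilon .
$$
\end{prop}

\begin{proof}
Choose $k$ disjoint balls of radius $4s$ in $B$, and use coordinates $x$ centered in each of them. For small $\mu$ put $a=\mu^{m+1/2}$. Let
$$
g'=\exp\big(a\chi_s(x)\hat H(x/\mu)\big)
$$
on each ball, and $g'=g$ elsewhere. Then $g'\to g$ smoothly as $\mu\to0$. From now on $I=I_{g'}$, and $o(1)$ refers to $\mu\to0$.

Fix one of the wells and write $u_z$ for its continuation. These functions solve $-L_{g'}u=\kappa u_+^p+O(1)$ and converge in $H^1$ to a compact family. So they are uniformly bounded \cite{BK}. Put $e=\mu^{n-2}$ for the trivial well, and $e=\mu^{\frac{n-2}2}$ otherwise. The assumptions on $n$ give
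$$
e=o(a^2).
$$

(a) \emph{The new family.} Let $b_i(\zeta)=\chi_{2s}\sigma_{\mu\zeta}$ on the $i$th ball. Let $\ell^i$ be the $n+1$ functionals which define the space $N_{\xi,\mu}$ for the bubble $b_i(\zeta_0)$, and put $\ell'=(\ell,\ell^1,\dots,\ell^k)$. The map
$$
\pi(\zeta)=\Big(\int\sigma_{\zeta_0}^{p-1}Z_{\zeta_0,\alpha}\sigma_\zeta\Big)_{0\le\alpha\le n}
$$
is a diffeomorphism near $\zeta_0$. Let $\Omega$ be a small ball about $\zeta_0$, with $F>F(\zeta_0)$ on $\overline\Omega\setminus\{\zeta_0\}$. For $z\in\overline O$ and $\zeta_i\in\overline\Omega$,
$$
\ell'\Big(u_z+\sum b_i(\zeta_i)\Big)=(z,\pi(\zeta_1),\dots,\pi(\zeta_k))+O(e).
$$
Add to $u_z+\sum b_i(\zeta_i)$ a correction of norm $O(e)$, continuous in the parameters, which removes the error. Call the result $\Sigma$. By Proposition \ref{inv} and \eqref{holder}, $I''(\Sigma)$ is uniformly invertible on $\ker\ell'$ if $\Omega$ and $\mu$ are small.

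The $b_i=b_i(\zeta_i)$ have disjoint supports, and $u_z$ is bounded. So
\begin{gather*}
|(u_z+b_i)_+^{p+1}-(u_z)_+^{p+1}-b_i^{p+1}|\le C(b_i+b_i^p),\\
|(u_z+b_i)_+^p-(u_z)_+^p-b_i^p|\le Cb_i^{p/2},
\end{gather*}
and $|\langle u_z,b_i\rangle|\le C\int b_i$. For the trivial well all three quantities vanish. Integrating as in \eqref{overlap}, we obtain
$$
I(\Sigma)=I(u_z)+\sum I(b_i)+o(a^2),\qquad I'(\Sigma)=\sum I'(b_i)+o(a)\ \text{ on }\ker\ell' .
$$

Rescale by $\mu$ and apply Lemma \ref{expansion}, in which now $\theta\le C\mu^{1/2}$. Since $2m<n-2$, we have $\E(\hat H)<\infty$, and
$$
I(b_i)=I_0+a^2Q_{\zeta_i}(\hat H,0)+o(a^2).
$$
Also, $a^{-1}I'(b_i)$ differs by $o(1)$ in norm from the rescaling of the functional $Q_1(\hat H,\cdot)$ for $\sigma_{\zeta_i}$. In particular $\|I'(b_i)\|\le Ca$. The contraction principle gives a unique small $\phi\in\ker\ell'$ with $I'(\Sigma+\phi)=0$ on $\ker\ell'$. It is continuous in the parameters, and $\|\phi\|\le Ca$.

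(b) \emph{Its energy.} Since $I'(\Sigma+\phi)\phi=0$,
$$
I(\Sigma+\phi)=I(\Sigma)+\tfrac12I'(\Sigma)\phi+o(a^2).
$$
Take any sequence $\mu\to0$ with convergent parameters, and let $w_i$ be a weak limit of the rescaling of $\phi/a$ at the $i$th bubble. Test the equation for $\phi$ as in the proof of Proposition \ref{inv}. We find that $w_i$ is the critical point of $Q_{\zeta_i}(\hat H,\cdot)$ on
$$
\Big\{w\ \Big|\ \int\sigma_{\zeta_0}^{p-1}Z_{\zeta_0,\alpha}w=0,\ \alpha=0,\dots,n\Big\}.
$$
This space is a complement of the Jacobi fields of $\sigma_{\zeta_i}$. So $Q_{\zeta_i}(\hat H,0)+\frac12Q_1(\hat H,w_i)=F(\zeta_i)$. Hence, uniformly in the parameters,
\begin{equation}\label{newenergy}
I(\Sigma+\phi)=I(u_z)+kI_0+a^2\Big(\sum_iF(\zeta_i)+o(1)\Big).
\end{equation}
The minimum of \eqref{newenergy} is $c'+kI_0+a^2(kF(\zeta_0)+o(1))$. If $z\in\partial O$, the value exceeds the minimum by a fixed amount. If some $\zeta_i\in\partial\Omega$, it exceeds the minimum by $C^{-1}a^2$. So $\Sigma+\phi$ is a well over $O\times\pi(\Omega)^k$. Since $F(\zeta_0)<0$, its level is as stated.
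\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

Write a metric of positive scalar curvature as $e^h$ in normal coordinates, and replace it by $e^{(1-\chi_s)h}$. For small $s$ the change is small in $C^0$, and the scalar curvature changes by a bounded amount on a small ball. So we obtain a metric $g_0$ of positive Yamabe type which is Euclidean on a ball. Choose disjoint balls $B^1,B^2,\dots$ inside it.

Let $n\ge30$. We construct metrics $g_j$ with wells $W_A$, indexed by $A\subset\{1,\dots,j\}$, where $W_\emptyset$ is trivial. To pass from $g_{j-1}$ to $g_j$, apply Proposition \ref{glue} in $B^j$ to all the wells, with $k=1$ and $\varepsilon=2^{-j}I_0$. The well obtained from $W_A$ is called $W_{A\cup\{j\}}$.

At each step only finitely many wells and strict inequalities are present, and they persist on a closed $C^2$-neighborhood of $g_j$. Choose the later perturbations so small that all later metrics stay in this neighborhood, and that $g_j$ converges in $C^\infty$ to a metric $\tilde g$ of positive Yamabe type. For every finite set $A$ of positive integers we obtain a critical value $c_A$ of $I_{\tilde g}$, with $c_\emptyset=0$ and
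\begin{equation}\label{levels}
0<c_A+I_0-c_{A\cup\{j\}}<2^{-j}I_0\qquad\text{whenever }j\text{ exceeds all elements of }A .
\end{equation}
For $A\ne\emptyset$ we have $c_A>0$, so $c_A\in(n-2)\V_{\tilde g}$.

We claim that for all $A$, $k\ge1$ and $\varepsilon>0$, the interval $(c_A+kI_0-\varepsilon,c_A+kI_0)$ contains a set of critical values of order type $\omega^k$. By \eqref{levels}, a subsequence of $c_{A\cup\{j\}}+(k-1)I_0$ increases strictly to $c_A+kI_0$. For $k=1$ this is the claim. For $k>1$, induction gives a set of type $\omega^{k-1}$ between any two consecutive terms of the subsequence, and the claim follows.

Take $A=\emptyset$. Then $\V_{\tilde g}\cap(0,kV_0)$ contains a set of type $\omega^k$. In particular $\tilde g$ is not conformal to the standard metric, and Theorem \ref{main} gives the reverse inequality.

For $25\le n\le29$, apply Proposition \ref{glue} at step $j$ to the trivial well alone, with $k=k_j$ and $\varepsilon=2^{-j}I_0$. Let $k_j$ take every positive integer value infinitely often. Then, for each $k$, a sequence in $\V_{\tilde g}$ increases strictly to $kV_0$. So $\V_{\tilde g}$ is unbounded, and its order type is at least $\omega^2$. \qed

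\appendix
\section{Energy Expansion}

Write $Q(h,w)=Q(h,0)+Q_1(h,w)+Q(0,w)$, with $Q_1$ bilinear. The next lemma is stated for $\sigma=\sigma_{0,\mu}$, and holds for every $\sigma_\zeta$ by translation.

\begin{lem}\label{expansion}
The quadratic form $Q$ satisfies $|Q(h,w)|\le C(\E(h)+\|w\|^2)$, and so extends to all $h$ with $\E(h)<\infty$. Let $h$ be trace-free and compactly supported, with $\theta:=\sup(|h|+\rho|Dh|)\le1$. For $w\in\D^{1,2}$,
\begin{align*}
|I_{e^h}(\sigma+w)-I_0-Q(h,w)|&\le C\theta\big(\E(h)+\|w\|^2\big)+C\|w\|^{p+1},\\
|I'_{e^h}(\sigma)w-Q_1(h,w)|&\le C\theta\,\E(h)^{1/2}\|w\| .
\end{align*}
If $w$ is $\sigma$ or one of the $Z_{(0,\mu),\alpha}$, then $Q_1(h,w)=0$ and $|I'_{e^h}(\sigma)w|\le C\E(h)$. If $h$ is divergence-free, then
$$
Q(h,0)=\int\frac14(h^2)_{\alpha\beta}D_\alpha\sigma D_\beta\sigma-\frac{c(n)}8|Dh|^2\sigma^2,\qquad Q_1(h,w)=\int h_{\alpha\beta}D_{\alpha\beta}\sigma\,w .
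$$
\end{lem}

\begin{proof}
Let $g=e^h$. Since $\det g=1$, we have $R_g=-D_{\alpha\beta}g^{\alpha\beta}+P_h(Dh,Dh)$, where $P_h$ is a quadratic form depending smoothly on $h$. Hence
$$
I_g(v)=\int\tfrac12g^{\alpha\beta}D_\alpha vD_\beta v+c(n)D_\beta g^{\alpha\beta}\,vD_\alpha v+\tfrac{c(n)}2P_h(Dh,Dh)v^2-\tfrac{(n-2)^2}2v_+^{p+1}.
$$
Put $v=\sigma+w$ and expand. The term linear in $w$ vanishes, because $\sigma$ is a critical point. The term linear in $h$ is
$$
-\frac12\int h_{\alpha\beta}\big(D_\alpha\sigma D_\beta\sigma-c(n)D_{\alpha\beta}(\sigma^2)\big).
$$
It vanishes because the bracket is a multiple of $\delta_{\alpha\beta}$. This remains true for all multiples, translates and dilates of $\sigma$. Differentiating in these parameters gives $Q_1(h,w)=0$ for the stated $w$.

Put $X=\sigma(|Dh|+\rho^{-1}|h|)$ and $X'=|Dw|+\rho^{-1}|w|$, and note that $|D\sigma|\le C\sigma/\rho$. The quadratic terms are bounded pointwise by $C(X+X')^2$. The higher terms are bounded by $C\theta(X+X')^2+C|w|^{p+1}$, and those among them which are linear in $w$ by $C\theta XX'$. For the special $w$ we have $|w|+\rho|Dw|\le C\sigma$, and this last bound improves to $CX^2$. The estimates follow from the inequalities of Hardy and Sobolev.

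If $h$ is divergence-free, the part of $R_g$ of order at most two in $h$ is $-\frac14|Dh|^2$; see \cite[Proposition 4]{BM}. This gives the last two formulas.
\end{proof}

\end{document}
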